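# Extremal solutions of the 2-Hessian equation are smooth up to dimension eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the Gelfand-type problem
$$
S_2(D^2u)=\lambda f(u)\ \text{ in }\Omega,\qquad u<0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
$$
where $\Omega\subset\mathbb R^n$ is uniformly convex and $\sqrt f$ is an arbitrary smooth, positive, nonincreasing, convex and superlinear function. We prove that the extremal solution is smooth if $n\le 11$. This range is optimal, and was previously known for radial solutions. The result answers the analogue for $S_2$ of a question of Brezis, which Cabré, Figalli, Ros-Oton and Serra solved for the Laplacian. We also prove that the extremal solution belongs to $W^{2,3}(\Omega)$ in all higher dimensions. Both results follow from a Morrey estimate for the Hessian of a stable solution, with a constant independent of $f$.

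## 1. Introduction and main results

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. Our subject is the Dirichlet problem
$$
(P_\lambda)\qquad
\begin{cases}
S_2(D^2u)=\lambda f(u)&\text{in }\Omega,\\
u<0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
$$
with $\lambda>0$. Here $S_k(M)$ denotes the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $M$. Thus $S_1(D^2u)=\Delta u$ and
$$
S_2(M)=\tfrac12\big((\operatorname{tr}M)^2-|M|^2\big).
$$

A $C^2$ function $u$ is *admissible* if $\Delta u>0$ and $S_2(D^2u)>0$, that is, if $|D^2u|<\Delta u$. The function $S_2^{1/2}$ is concave on the corresponding cone of matrices; see [7, 20]. The coefficient matrix of the linearized operator,
$$
T=\Delta u\,I-D^2u,
$$
is divergence free, and $0<T<2\Delta u\,I$ when $u$ is admissible. A *solution* of $(P_\lambda)$ will always be an admissible function in $C^\infty(\overline\Omega)$.

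The assumptions on $f\in C^\infty((-\infty,0])$ are
$$
f>0,\qquad f'\le0,\qquad \sqrt f\ \text{ is convex},\qquad \lim_{t\to-\infty}\frac{\sqrt{f(t)}}{|t|}=\infty. \tag{1.1}
$$
Since $S_2^{1/2}$ is homogeneous of degree one, these are the exact counterparts of the usual hypotheses for the Laplacian. They hold for $e^{-u}$ and for $(1-u)^q$ with $q>2$. They impose no upper bound on the growth of $f$, and $ff''/(f')^2$ need not have a limit.

**Definition 1.1.** An admissible solution of $S_2(D^2u)=h(u)$ in $\Omega$ is *stable* if
$$
\int_\Omega \big(T(D\xi,D\xi)+h'(u)\xi^2\big)\,dx\ge0\qquad\text{for all }\xi\in C^1_c(\Omega). \tag{1.2}
$$

**Definition 1.2.** A solution of $(P_\lambda)$ is *maximal* if it lies above every other solution of $(P_\lambda)$.

If $\Omega$ is uniformly convex, maximal solutions $u_\lambda$ exist for $\lambda$ in a bounded interval $(0,\lambda^*)$ and are stable (Theorem 1.3 below). As $\lambda\uparrow\lambda^*$ they decrease to a function $u^*\in L^1(\Omega)$, the *extremal solution*. The question is whether $u^*$ is bounded.

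For the Laplacian, Joseph and Lundgren [12] treated exponential and power nonlinearities in a ball, and Crandall and Rabinowitz [9] treated them in general domains. Brezis [1] asked whether $u^*$ is bounded for every convex superlinear nonlinearity when $n\le9$. Brezis and Vázquez [2] asked whether it always has finite energy. After partial results in [3, 4, 15], both questions were settled by Cabré, Figalli, Ros-Oton and Serra [5]. The optimal dimension for the $p$-Laplacian with $p>2$, in strictly convex domains, was reached in [6].

For Hessian operators, the radial theory identifies $2k+8$ as the critical dimension. This was shown by Jacobsen and Schmitt [11] for the exponential. Sánchez and Vergara [16] treated powers and found the corresponding Joseph–Lundgren exponent $q_{JL}(k)$. Navarro and Sánchez [14] proved that radial stable solutions are bounded for general nonlinearities when $n<2k+8$. Wang and Lei [21] expressed the expectation that the radial critical exponents remain relevant without symmetry. To our knowledge, the optimal dimension for general nonlinearities has not been established in the literature outside the radial class for any $2\le k<n/2$. The recent interior Hessian estimates for $S_2$, such as [13], presuppose bounds on the solution and so do not decide this question.

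We settle it for $k=2$.

**Theorem 1.1.** *Let $n\ge4$, let $\Omega\subset\mathbb R^n$ be smooth, bounded and uniformly convex, and let $f$ satisfy (1.1).*

*(I) If $n\le11$, then $u^*\in C^\infty(\overline\Omega)$ and $u^*$ is a solution of $(P_{\lambda^*})$.*

*(II) For every $n\ge 4$, $u^*$ belongs to $W^{2,3}(\Omega)\cap W^{1,3}_0(\Omega)$ and satisfies $S_2(D^2u^*)=\lambda^*f(u^*)$ almost everywhere.*

We leave aside $n\le3$, where all admissible functions obey an interior Hölder estimate [18].

*Remark 1.1.* Both statements are sharp in the unit ball. If $n\ge12$ and $f(u)=e^{-u}$, then $u^*=4\log|x|$; see [11]. If $n\ge13$ and $f(u)=(1-u)^q$ with $q=q_{JL}(2)$, the analysis in [16] gives
$$
u^*=1-|x|^{-\tau},\qquad \tau=\tfrac19\big(3n-20-2\sqrt{6n-8}\big).
$$
This function lies in $W^{2,s}$ only for $s<n/(\tau+2)$, a number that tends to $3$ as $n\to\infty$. Hence no exponent larger than $3$ works in all dimensions.

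The main idea of the proof is as follows. In [5] the stability inequality is tested with a weighted radial derivative. We use instead
$$
H=T(x,x)=|x|^2\Delta u-D^2u(x,x).
$$
This function is positive by admissibility. It is also a sum of second derivatives of $u$ along rotations and a multiple of the derivative along dilations. Convexity of $\sqrt f$ therefore makes it a subsolution of the linearized equation, with a gain that we compute in the Emden–Fowler variables $x=e^t\omega$. Two divergence identities on the cylinder convert this gain into a positive multiple of $H^3$, which exceeds the cost of the weight when $n\le11$. For the solution $4\log|x|$, the gain is $2(n-4)$ and the cost of the scale-invariant weight is $(n-4)^2/4$. They balance at $n=12$.

Testing stability with a second order quantity goes back to Simons [17]. Morrey estimates for Hessian integrals, with a right-hand side of controlled regularity, were obtained by Urbas [19]. The estimate that we obtain is local and independent of the nonlinearity. Throughout the paper,
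$$
\gamma=\min\{n,11\}-\tfrac{39}{10}.
$$

**Theorem 1.2.** *Let $n\ge4$ and let $U\Subset U'\Subset\Omega$ be bounded open sets. Let $u\in C^4(\Omega)$ be a stable admissible solution of $S_2(D^2u)=f(u)$, where $f\in C^2$ is positive and $\sqrt f$ is convex. Then*
$$
\int_{B_\rho(x_0)}|D^2u|^3\,dx\le C\rho^{\gamma-2}\int_{\Omega\setminus U'}|D^2u|^3\,dx \tag{1.3}
$$
*for $x_0\in \overline U$ and $0<\rho\le\rho_0:=\frac14\operatorname{dist}(U,\partial U')$. If $n\le11$, then also*
$$
\|u\|_{C^{1/30}(\overline U)}\le C\big(\|u\|_{L^1(\Omega)}+\|D^2u\|_{L^3(\Omega\setminus U')}\big). \tag{1.4}
$$
*The constants depend only on $n$, $U$, $U'$ and $\Omega$.*

The right-hand sides involve the Hessian only in a layer next to the boundary. We bound it there by reflection and barrier arguments, which use the convexity of $\Omega$. Nonconvex domains and the operators $S_k$ with $k\ge3$ are not treated in this paper.

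The last statement provides the branch that defines $u^*$. It is of a standard type (see [9] for the Laplacian and [16] for Hessian equations in a ball). We include a proof because we need the stability of the branch.

**Theorem 1.3.** *Let $\Omega$ be smooth, bounded and uniformly convex, and let $f$ satisfy (1.1). There is $\lambda^*\in(0,\infty)$ with the following properties.*

*(a) For $0<\lambda<\lambda^*$, problem $(P_\lambda)$ has a maximal solution $u_\lambda$. The first Dirichlet eigenvalue of $-T^{ij}\partial_{ij}+\lambda f'(u_\lambda)$ is positive, so $u_\lambda$ is stable.*

*(b) The family $u_\lambda$ is nonincreasing in $\lambda$ and bounded in $L^1(\Omega)$.*

*(c) For $\lambda>\lambda^*$ there is no solution.*

## 2. Proof of Theorem 1.3

We use the following classical facts for smooth uniformly convex domains; see [7, 8, 20].

- The Dirichlet problem with a positive constant right-hand side and zero boundary values has a smooth admissible solution.
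- Admissible functions obey the comparison principle for $S_2$.
- If $\lambda$ ranges in a compact subset of $(0,\infty)$, a uniformly bounded family of solutions of $(P_\lambda)$ is bounded in $C^j(\overline\Omega)$ for every $j$. We refer to this as the *global estimate*.

Given a solution $u$ of $(P_\lambda)$, put
$$
L\varphi=\operatorname{div}(TD\varphi)-\lambda f'(u)\varphi=T^{ij}\varphi_{ij}-\lambda f'(u)\varphi.
$$
Call $u$ *strictly stable* if the first Dirichlet eigenvalue of $-L$ is positive.

**Lemma 2.1.** *Let $u$ solve $(P_\lambda)$, let $\Sigma\subset\Omega$ be open, and let $v\in C^2(\overline\Sigma)$ be admissible and nonpositive. Then*
$$
L(v-u)\ge2\sqrt{\lambda f(u)}\,\Big(S_2(D^2v)^{1/2}-\sqrt{\lambda f(v)}\Big)\quad\text{in }\Sigma. \tag{2.1}
$$
*If moreover $u$ is strictly stable, $S_2(D^2v)\ge\lambda f(v)$ in $\Sigma$, and $v\le u$ on $\partial\Sigma$, then $v\le u$ in $\Sigma$.*

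*Proof.* The function $(M,t)\mapsto S_2(M)^{1/2}-\sqrt{\lambda f(t)}$ is concave and vanishes at $(D^2u,u)$. Inequality (2.1) says that it lies below its tangent plane at that point.

Under the additional hypotheses, $L(v-u)\ge0$. Multiplying by $(v-u)^+$ and integrating by parts, we find that the quadratic form of $-L$ is nonpositive on $(v-u)^+$. Strict stability forces $(v-u)^+=0$. ∎

In particular, a strictly stable solution of $(P_\lambda)$ lies above every solution of $(P_{\bar\lambda})$ with $\bar\lambda\ge\lambda$.

Extend $f$ smoothly to $\mathbb R$. The implicit function theorem, applied at $s=0$ to $S_2(D^2v)=f(sv)$ with zero boundary values, gives admissible solutions $v_s$ for small $s$. For small $s>0$, the function $sv_s$ is a strictly stable solution of $(P_{s^2})$. Thus the supremum $\lambda^*$ of the parameters for which a solution exists is positive, and (c) holds by definition.

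Suppose that $\bar u$ solves $(P_{\bar\lambda})$. Let $I$ be the set of $\lambda\in(0,\bar\lambda)$ for which a strictly stable solution $u_\lambda$ exists. This set is nonempty, and it is open by the implicit function theorem.

To see that it is closed, let $\lambda_j\in I$ tend to $\lambda\in(0,\bar\lambda)$. Since $\bar u\le u_{\lambda_j}\le0$, the global estimate gives a subsequence converging smoothly to a solution $u\ge\bar u$ of $(P_\lambda)$. By (2.1), $L(u-\bar u)<0$. Multiplying by the positive first eigenfunction of $-L$ and integrating by parts shows that the first eigenvalue is positive. Hence $I=(0,\bar\lambda)$. This proves (a) and the monotonicity in (b).

Finally, let $\phi>0$ be the first Dirichlet eigenfunction of $-\Delta$, with eigenvalue $\mu_1$. Every solution satisfies $\Delta u\ge\sqrt{\lambda f(u)}$, so
$$
\mu_1\int_\Omega|u|\phi=\int_\Omega\phi\,\Delta u\ge\sqrt\lambda\int_\Omega\sqrt{f(u)}\,\phi. \tag{2.2}
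$$
By (1.1), $\sqrt{f(t)}\ge c|t|$, and therefore $\lambda^*<\infty$. For $\lambda\ge\lambda^*/2$, superlinearity and (2.2) give $\int|u|\phi\le C$, hence $\int\phi\,\Delta u\le C$. Let $-\Delta\zeta=1$ in $\Omega$ with $\zeta=0$ on $\partial\Omega$. Then $\zeta\le C\phi$, and
$$
\int_\Omega|u|=\int_\Omega\zeta\,\Delta u\le C.
$$
This completes the proof of (b). ∎

## 3. Proof of Theorem 1.2

In this section $L=T^{ij}\partial_{ij}-f'(u)$ and $m=n-1$. For a symmetric matrix $X$ and $s\in\mathbb R$,
$$
S_2(X-sD^2u)=S_2(X)-s\,T\!:\!X+s^2f(u).
$$
Minimizing the right-hand side over $s$ gives
$$
-2S_2(X)+\frac{(T\!:\!X)^2}{2f(u)}\ge-2S_2(X-sD^2u)\qquad\text{for every }s\in\mathbb R. \tag{3.1}
$$
The left-hand side of (3.1) is nonnegative, since we may choose $s$ so that $X-sD^2u$ is traceless.

Take any point of $\Omega$ as the origin and write $x=e^t\omega$ with $\omega\in\mathbb S^m$. In the rest of this section, $\nabla$ and $\operatorname{div}$ refer to the round sphere. In an orthonormal frame whose first vector is $\omega$,
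$$
|x|^2D^2u=\begin{pmatrix}z&b^{\mathsf T}\\ b&A\end{pmatrix},\qquad
z=u_{tt}-u_t,\quad b=\nabla(u_t-u),\quad A=\nabla^2u+u_tI. \tag{3.2}
$$
Define
$$
H=\operatorname{tr}A=T(x,x)>0,\qquad p=\frac bH,\qquad E=\frac AH-\frac Im,\qquad \Phi=\frac{|x|^4f(u)}{H^2}>0.
$$
The tensor $E$ is symmetric and traceless. Since
$$
|x|^4S_2(D^2u)=zH+\tfrac12(H^2-|A|^2)-|b|^2,
$$
the equation takes the form
$$
\frac zH=\Phi-\frac{m-1}{2m}+\frac12|E|^2+|p|^2. \tag{3.3}
$$

**Lemma 3.1.** *In $\Omega\setminus\{0\}$ we have $|x|^4LH\ge H^2J$, where*
$$
J=|\nabla E|^2+2|\nabla p|^2+2m|E|^2+2(m-1)|p|^2+4m\Phi.
$$

*Proof.* Let $Z_{ij}=x_i\partial_j-x_j\partial_i$. The spherical Laplacian is $\sum_{i<j}Z_{ij}^2$, so
$$
H=\sum_{i<j}Z_{ij}^2u+m\,x\cdot Du. \tag{3.4}
$$
Differentiating the equation and using $T\!:\!D^2u=2f(u)$, we obtain
$$
L(x\cdot Du)=4f(u). \tag{3.5}
$$

Let $Z$ be one of the fields $Z_{ij}$ and put $X=D^2(Zu)$. The equation is invariant under the flow of $Z$. Differentiating it once and twice along this flow gives
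$$
T\!:\!X=f'(u)Zu,\qquad L(Z^2u)=-2S_2(X)+f''(u)(Zu)^2.
$$
Convexity of $\sqrt f$ means that $f''\ge(f')^2/(2f)$. By (3.1), at each point and for every $s$,
$$
L(Z^2u)\ge-2S_2(X-sD^2u).
$$

The field $Z$ is a Killing field of $\mathbb S^m$ and commutes with $\partial_t$. Hence the blocks of $|x|^2X$ are the Lie derivatives $Zz$, $\mathcal L_Zb$ and $\mathcal L_ZA$. Choose $s=ZH/H$. Then $|x|^2(X-sD^2u)$ has off-diagonal block $H\mathcal L_Zp$ and lower right block $H\mathcal L_ZE$. The latter is traceless, so the upper left entry does not contribute to $S_2$. Consequently
$$
|x|^4L(Z^2u)\ge H^2\big(|\mathcal L_ZE|^2+2|\mathcal L_Zp|^2\big). \tag{3.6}
$$

We now sum over $i<j$. The sum does not depend on the orthonormal basis of $\mathbb R^n$, so we may assume that $\omega=e_n$ and that $E$ is diagonal there.

At this point the fields $Z_{in}$, $i\le m$, form an orthonormal basis of the tangent space and have zero covariant derivative. They contribute $|\nabla E|^2+2|\nabla p|^2$.

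The fields $Z_{ij}$ with $i<j\le m$ vanish at this point and act by infinitesimal rotations. Thus
$$
|\mathcal L_{Z_{ij}}E|^2=2(E_{ii}-E_{jj})^2,\qquad|\mathcal L_{Z_{ij}}p|^2=p_i^2+p_j^2.
$$
Since $\operatorname{tr}E=0$, they contribute $2m|E|^2+2(m-1)|p|^2$. The lemma follows from (3.4)–(3.6). ∎

**Lemma 3.2.** *Let $P=I-A/H=\frac{m-1}mI-E$. Then*
$$
\tfrac13\big[\partial_t(H^3)-\operatorname{div}(H^3p)\big]=H^3N_1,\qquad \operatorname{div}(H^3Pp)=H^3N_2,
$$
*where*
$$
\begin{aligned}
N_1&=\tfrac23\operatorname{div}p+m\Phi+\tfrac m2|E|^2+m|p|^2-\tfrac{n-4}2,\\
N_2&=\tfrac{m-1}m\operatorname{div}p-E\!:\!\nabla p+2p\cdot\operatorname{div}E+3(m-1)|p|^2.
\end{aligned}
$$

*Proof.* From $H=\Delta_{\mathbb S^m}u+mu_t$ and (3.2) we get $H_t=\operatorname{div}b+H+mz$. Since $b=Hp$, the terms containing $p\cdot\nabla H$ cancel in the first expression, and
$$
\tfrac13\big[\partial_t(H^3)-\operatorname{div}(H^3p)\big]=H^3\Big(\tfrac23\operatorname{div}p+1+\frac{mz}H\Big).
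$$
Substituting (3.3) proves the first identity.

On $\mathbb S^m$ we have $\operatorname{div}\nabla^2u=\nabla\Delta_{\mathbb S^m}u+(m-1)\nabla u$. It follows that $\operatorname{div}(HI-A)=(m-1)b$. As $HI-A=HP$ and $\operatorname{div}P=-\operatorname{div}E$, this reads
$$
P\nabla H=H\big((m-1)p+\operatorname{div}E\big).
$$
Inserting this into
$$
\operatorname{div}(H^3Pp)=3H^2\,p\cdot P\nabla H-H^3\,p\cdot\operatorname{div}E+H^3\,P\!:\!\nabla p
$$
proves the second identity. ∎

Neither $N_1$ nor $N_2$ contains $\nabla H$. This matters because $J$ gives no bound for that quantity. We combine them using the constants
$$
\mu=\tfrac25\big(\min\{n,11\}-2\big),\qquad\beta=\frac{2\mu m}{3(m-1)},\qquad\alpha=\frac{\gamma-(n-4)}3.
$$
Note that $\alpha=1/30$ when $n\le11$.

**Lemma 3.3.** *At every point of $\Omega\setminus\{0\}$,*
$$
J-\mu(N_1-\alpha)+\beta N_2\ge\frac{\gamma^2}4+\frac1{50}.
$$

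*Proof.* The choice of $\beta$ cancels the terms in $\operatorname{div}p$. Using $3\beta(m-1)=2\mu m$, we can write the left-hand side as
$$
Q_1+Q_2+(4-\mu)m\Phi+\mu\Big(\frac{n-4}2+\alpha\Big),
$$
where
$$
\begin{aligned}
Q_1&=2|\nabla p|^2-\beta\,E\!:\!\nabla p+\tfrac12(4-\mu)m|E|^2,\\
Q_2&=|\nabla E|^2+2\beta\,p\cdot\operatorname{div}E+\big(2(m-1)+\mu m\big)|p|^2.
\end{aligned}
$$
If $m\le10$, then $\mu=\frac25(m-1)$ and $\beta=\frac{4m}{15}$. If $m>10$, then $\mu=\frac{18}5$ and $\beta=\frac{12m}{5(m-1)}$. In both cases
$$
\mu\le\min\{\tfrac{18}5,\ \tfrac25(m-1)\},\qquad\beta\le\min\{\tfrac83,\ \tfrac{4m}{15}\}.
$$
In particular the term in $\Phi$ is positive. Completing the square gives
$$
Q_1\ge\Big(\frac m5-\frac{\beta^2}8\Big)|E|^2\ge\Big(\frac m5-\frac{4m}{45}\Big)|E|^2\ge0.
$$

Next, each $\nabla_lE$ is symmetric and traceless. Hence $p\cdot\operatorname{div}E=\sum_l\nabla_lE\!:\!Y_l$, where
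$$
Y_l=\tfrac12(e_l\otimes p+p\otimes e_l)-\frac{p_l}mI,\qquad\sum_{l=1}^m|Y_l|^2=\frac{(m-1)(m+2)}{2m}|p|^2.
$$
Therefore
$$
|\nabla E|^2+2\beta\,p\cdot\operatorname{div}E\ge-\beta^2\sum_l|Y_l|^2=-\tfrac13\beta\mu(m+2)|p|^2\ge-\mu(m+2)|p|^2.
$$
Since $\mu\le m-1$, this gives $Q_2\ge0$.

It remains to estimate the constant term. Put $a=n-4$. For $0\le a\le7$,
$$
\mu\Big(\frac a2+\alpha\Big)-\frac{\gamma^2}4=\frac25(a+2)\Big(\frac a2+\frac1{30}\Big)-\frac14\Big(a+\frac1{10}\Big)^2.
$$
This is a concave function of $a$. Its values at $a=0$ and $a=7$ are $29/1200$ and $47/400$, both larger than $1/50$. For $a\ge7$ the numbers $\mu$ and $\gamma$ are fixed, while $\frac a2+\alpha=\frac a6+\frac\gamma3$ increases with $a$. ∎

**Lemma 3.4.** *For every $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$,*
$$
\int\chi^2\,T(\omega,\omega)^3|x|^{2-\gamma}dx\le C(n)\,R(\chi),
$$
*where*
$$
R(\chi)=\int(\Delta u)^3|x|^{2-\gamma}\big(|x||D\chi|+|x|^2|D\chi|^2\big)dx.
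$$

*Proof.* Assume first that $\chi$ vanishes near the origin. Introduce the measure
$$
d\nu=T(\omega,\omega)^3|x|^{2-\gamma}dx=H^3|x|^{-4-\gamma}dx=e^{-3\alpha t}H^3\,dt\,d\omega.
$$
Take $\xi=H\eta$ in (1.2), with $\eta=\chi|x|^{-\gamma/2}$. Because $T$ is divergence free, an integration by parts gives
$$
\int\eta^2H\,LH\,dx\le\int H^2\,T(D\eta,D\eta)\,dx.
$$
On the left we apply Lemma 3.1 and $H>0$. On the right we use $T(x,x)=H$ and $0<T<2\Delta u\,I$. The result is
$$
\int\chi^2J\,d\nu\le\frac{\gamma^2}4\int\chi^2d\nu+CR(\chi). \tag{3.7}
$$

Now multiply the identities of Lemma 3.2 by $\chi^2e^{-3\alpha t}$ and integrate by parts on $\mathbb R\times\mathbb S^m$. The quantities
$$
H^3,\qquad H^3p=H^2b,\qquad H^3Pp=H(HI-A)b
$$
are bounded by $C|x|^6(\Delta u)^3$, and $|\chi_t|+|\nabla\chi|\le2|x||D\chi|$. Hence
$$
\Big|\int\chi^2(N_1-\alpha)\,d\nu\Big|+\Big|\int\chi^2N_2\,d\nu\Big|\le CR(\chi). \tag{3.8}
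$$
Lemma 3.3, together with (3.7) and (3.8), yields $\frac1{50}\int\chi^2d\nu\le CR(\chi)$.

For general $\chi$, apply this to $\chi(x)\chi_0(x/\varepsilon)$, where $\chi_0$ is a smooth cutoff equal to $0$ in $B_1$ and to $1$ outside $B_2$. Since $D^2u$ is bounded near the origin, the additional error is $O(\varepsilon^{n+2-\gamma})$. It tends to zero with $\varepsilon$. ∎

We can now prove the theorem. Put $\Theta=\|D^2u\|_{L^3(\Omega\setminus U')}$, and fix a cutoff $\chi\in C^\infty_c(\Omega)$ equal to $1$ on $U'$. Apply Lemma 3.4 with origin at any point $y$ such that $\operatorname{dist}(y,U)\le2\rho_0$. The support of $D\chi$ is at distance at least $2\rho_0$ from $y$, so
$$
\int_{U'}T(\omega_y,\omega_y)^3|x-y|^{2-\gamma}dx\le C\Theta^3,\qquad\omega_y=\frac{x-y}{|x-y|}. \tag{3.9}
$$
For fixed $x$, the mean of $T(\omega,\omega)$ over unit vectors $\omega$ is $\frac{n-1}n\Delta u(x)$. Jensen's inequality therefore gives
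$$
\int_{B_\rho(x)}T(\omega_y,\omega_y)^3|x-y|^{2-\gamma}dy\ge c\,\rho^{n+2-\gamma}(\Delta u(x))^3.
$$
Integrate (3.9) over $y\in B_{2\rho}(x_0)$, and keep only the pairs with $x\in B_\rho(x_0)$ and $y\in B_\rho(x)$. We obtain
$$
\rho^{n+2-\gamma}\int_{B_\rho(x_0)}(\Delta u)^3dx\le C\rho^n\Theta^3.
$$
Since $|D^2u|<\Delta u$, this is (1.3).

If $n\le11$, then $\gamma-2=n-6+3\alpha$ with $\alpha=1/30$. By (1.3) and Hölder's inequality,
$$
\int_{B_\rho(x_0)}|D^2u|\le C\Theta\rho^{n-2+\alpha}.
$$
After enlarging $U$ slightly, we may assume this for all $x_0$ in a fixed neighbourhood of $\overline U$ and all $\rho$ below a fixed radius.

Let $u^\rho$ be the convolution of $u$ with a standard radial mollifier supported in $B_\rho$. Mollification preserves affine functions, so Poincaré's inequality gives
$$
|u^\rho-u^{\rho/2}|(x_0)+\rho\,|Du^\rho-Du^{\rho/2}|(x_0)\le C\rho^{2-n}\int_{B_\rho(x_0)}|D^2u|\le C\Theta\rho^\alpha.
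$$
Summing over dyadic radii, we find
$$
|u-u^\rho|\le C\Theta\rho^\alpha,\qquad|u^\rho|+\rho^{1-\alpha}|Du^\rho|\le C\big(\Theta+\|u\|_{L^1(\Omega)}\big).
$$
Choosing $\rho=|x-x'|$ for nearby points $x,x'\in\overline U$ proves (1.4). ∎

## 4. Proof of Theorem 1.1

Let $\lambda\in[\lambda^*/2,\lambda^*)$, and write $u=u_\lambda$ and $h=\lambda f$. All constants in this section are independent of $\lambda$. Since $h(u)\ge\lambda^*f(0)/2$, both $h(u)$ and $\Delta u$ are bounded below by a positive constant.

Fix a defining function $\psi\in C^\infty(\overline\Omega)$ with $D^2\psi\ge I$, $\psi<0$ in $\Omega$ and $\psi=0$ on $\partial\Omega$. Set
$$
\Omega_\delta=\{x\in\Omega:\psi(x)>-\delta\}.
$$
The first lemma adapts an argument of de Figueiredo, Lions and Nussbaum [10].

**Lemma 4.1.** *There are $\delta>0$ and $C$ such that $|u|\le C$ in $\Omega_\delta$.*

*Proof.* Since $\Omega$ is smooth and uniformly convex, there is $\varepsilon_0>0$ with the following property. For every unit vector $e$, every cap $\Sigma=\Omega\cap\{x\cdot e>s\}$ of height at most $\varepsilon_0$ is mapped into $\Omega$ by reflection in $\{x\cdot e=s\}$.

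Let $v$ be the composition of $u$ with this reflection. Then $v$ solves the same equation in $\Sigma$, and $v\le u$ on $\partial\Sigma$. By Lemma 2.1, $v\le u$ in $\Sigma$. Hence $\partial_eu\ge0$ on the base of the cap. Varying $s$, we see that $\partial_eu\ge0$ throughout the cap of height $\varepsilon_0$.

Let $x$ be sufficiently close to $\partial\Omega$. It follows that $u(x-te)\le u(x)$ for $0\le t\le\varepsilon_0/2$ and for all $e$ within a fixed small angle of the outer normal at the boundary point nearest to $x$. Thus $|u|\ge|u(x)|$ on a cone of fixed volume. Theorem 1.3(b) finishes the proof. ∎

The next lemma localizes the boundary estimates of [7] and the Pogorelov estimate of [8]. We give the details because no bound on $u$ is yet available outside $\Omega_\delta$.

**Lemma 4.2.** *There are $\delta'>0$ and $C$ such that $|Du|+|D^2u|\le C$ in $\Omega_{\delta'}$.*

*Proof.* By Lemma 4.1, $h(u)$ and $h'(u)$ are bounded in $\Omega_\delta$. Write $\mathcal T=T^{ij}\partial_{ij}$.

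*Step 1: the gradient.* The comparison principle gives $u\le c\psi$ in $\Omega$ and $u\ge C\psi$ in $\Omega_\delta$. In particular $c\le|Du|\le C$ on $\partial\Omega$.

We use the interior gradient estimate of Chou and Wang ([8]; see also [20, §4]): if $v\in C^3(B_1)$ is admissible and $S_2(D^2v)=g(v)^2$ with $g>0$, then $|Dv(0)|$ is bounded in terms of $n$, $\sup|v|$ and $\|g\|_{C^{0,1}}$.

For $x$ near the boundary, put $d=\operatorname{dist}(x,\partial\Omega)$ and $v(y)=u(x+dy)/d$. This function is uniformly bounded in $B_1$ and solves $S_2(D^2v)=d^2h(dv)$. After decreasing $\delta$, we conclude that $|Du|\le C$ in $\overline{\Omega_\delta}$.

*Step 2: the Hessian on $\partial\Omega$.* Take a boundary point as the origin. Let $e_n$ be the inner normal and let $e_1,\dots,e_{n-1}$ be principal directions, with curvatures $\kappa_i\ge c$. The boundary condition gives
$$
u_{ij}(0)=|Du(0)|\,\kappa_i\delta_{ij}\qquad\text{for }i,j<n.
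$$
For $i<n$, the field $Z=(1-\kappa_ix_n)\partial_i+\kappa_ix_i\partial_n$ generates rigid motions. Hence $|\mathcal T(Zu)|=|h'(u)Zu|\le C$ in $\Omega_\delta$. The normal component of $Z$ on $\partial\Omega$ is $O(|x|^2)$. Together with Step 1, this gives $|Zu|\le C|x|^2$ on $\partial\Omega_\delta$.

By uniform convexity, $\Omega\subset B_R(Re_n)$ for a fixed $R$. The function $w=4Rx_n-|x|^2$ therefore satisfies
$$
w\ge|x|^2,\qquad\mathcal Tw=-2(n-1)\Delta u\le-c.
$$
The maximum principle gives $|Zu|\le Cw$ in $\Omega_\delta$, and so $|u_{in}(0)|\le C$. The equation is affine in $u_{nn}$, with coefficient $\sum_{i<n}u_{ii}(0)\ge c$. It follows that $|u_{nn}(0)|\le C$.

*Step 3: the Hessian in the layer.* Put $\varrho=1+K\psi-u$, with $K$ so large that $\varrho<0$ on $\{\psi=-\delta\}$. In $\Omega_\delta$ we have
$$
|\varrho|+|D\varrho|\le C,\qquad\mathcal T\varrho\ge-2h(u)\ge-C.
$$
Moreover $\varrho\ge\frac12$ in $\Omega_{\delta'}$, where $\delta'=1/(2K)<\delta$. Let $s=\Delta u$ and consider
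$$
W=\log s+4\log\varrho+\frac\varepsilon2|Du|^2\qquad\text{on }\overline{\Omega_\delta}\cap\{\varrho>0\},
$$
where $\varepsilon>0$ will be fixed below. It suffices to show that $\varrho s\le C$ at a maximum point of $W$. By Step 2 we may assume that this point is interior.

Choose coordinates in which $D^2u$ is diagonal at that point, with eigenvalues $\Lambda_1\ge\dots\ge\Lambda_n$. Put
$$
T_i=s-\Lambda_i,\qquad\ell_i=\frac{\partial_is}s,\qquad q_i=\frac{\partial_i\varrho}\varrho.
$$
Taking the Laplacian of the equation gives
$$
\mathcal Ts=\sum_l\Big(|D^2u_l|^2-(\partial_ls)^2+h''(u)u_l^2\Big)+h'(u)s.
$$
The matrix $X=\operatorname{diag}(u_{11l},\dots,u_{nnl})$ satisfies $T\!:\!X=h'(u)u_l$. Since the left-hand side of (3.1) is nonnegative and $h''\ge(h')^2/(2h)$,
$$
\sum_iu_{iil}^2-(\partial_ls)^2+h''(u)u_l^2\ge0.
$$
The off-diagonal entries of the matrices $D^2u_l$ then give
$$
\mathcal Ts\ge2\sum_l\sum_{i\ne l}u_{iil}^2-Cs.
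$$
Also $\mathcal T(\frac12|Du|^2)\ge\sum_iT_i\Lambda_i^2-C$. Hence $\mathcal TW\le0$ implies
$$
0\ge\frac2s\sum_l\sum_{i\ne l}u_{iil}^2+\sum_iT_i\big(\varepsilon\Lambda_i^2-\ell_i^2-4q_i^2\big)-\frac C\varrho. \tag{4.1}
$$

The condition $DW=0$ reads $\ell_i+4q_i+\varepsilon u_i\Lambda_i=0$. Solving it for $\ell_i$, and then for $q_i$, gives the two bounds
$$
\ell_i^2+4q_i^2\le\frac C{\varrho^2}+C_0\varepsilon^2\Lambda_i^2,\qquad
\ell_i^2+4q_i^2\le\frac32\ell_i^2+C_0\varepsilon^2\Lambda_i^2, \tag{4.2}
$$
where $C_0$ depends only on the gradient bound. Fix $\varepsilon=1/(2C_0)$. Let $\theta>0$ be a small dimensional constant, chosen in Case 2.

*Case 1: $\sum_{i\ge2}\Lambda_i^2\ge\theta^2s^2$.* For $i\ge2$ we have $\Lambda_i\le s/\sqrt2$, because $|D^2u|<s$. Thus $T_i\ge s/4$. Using the first bound in (4.2) for every $i$, we deduce from (4.1) that
$$
0\ge\frac{\varepsilon\theta^2}8s^3-\frac{Cs}{\varrho^2}-\frac C\varrho.
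$$
Hence $\varrho s\le C$.

*Case 2: $\sum_{i\ge2}\Lambda_i^2<\theta^2s^2$.* Now $\Lambda_1=s(1+O(\theta))$. The differentiated equation $\sum_iT_iu_{iil}=h'(u)u_l$ can be written as
$$
T_l\,\partial_ls=h'(u)u_l+\sum_{i\ne l}(\Lambda_i-\Lambda_l)u_{iil}.
$$
For $l\ge2$ we have $T_l=s(1+O(\theta))$ and $\sum_{i\ne l}(\Lambda_i-\Lambda_l)^2=s^2(1+O(\theta))$. If $\theta$ is small, the Cauchy–Schwarz inequality and $s\ge c$ give
$$
\frac32T_l\ell_l^2\le\frac2s\sum_{i\ne l}u_{iil}^2+C\qquad\text{for }l\ge2.
$$
Use the second bound in (4.2) for $i\ge2$ and the first for $i=1$. Then (4.1) yields
$$
0\ge T_1\Big(\frac\varepsilon2\Lambda_1^2-\frac C{\varrho^2}\Big)-\frac C\varrho. \tag{4.3}
$$
Furthermore $2h(u)\le s^2-\Lambda_1^2\le2sT_1$, so $T_1\ge c/s$. If $\frac\varepsilon4\Lambda_1^2\le C\varrho^{-2}$, then $\varrho s\le C$ directly. Otherwise (4.3) gives $cs\le C/\varrho$, which is the same conclusion.

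In both cases $W\le C$. Hence $|D^2u|<s\le C$ in $\Omega_{\delta'}$. ∎

We return to Theorem 1.1. Choose $U\Subset U'\Subset\Omega$ with $\Omega\setminus U\subset\Omega_{\delta'}$. By Theorem 1.3 and Lemma 4.2, the functions $u_\lambda$ are stable and
$$
\|u_\lambda\|_{L^1(\Omega)}+\|D^2u_\lambda\|_{L^3(\Omega\setminus U)}\le C\qquad\text{for }\lambda^*/2\le\lambda<\lambda^*.
$$
We apply Theorem 1.2 with the nonlinearity $\lambda f$.

If $n\le11$, estimate (1.4) bounds $u_\lambda$ in $U$, and Lemma 4.1 bounds it in $\Omega\setminus U$. By the global estimate, $u_\lambda\to u^*$ in $C^\infty(\overline\Omega)$. The limit satisfies $S_2(D^2u^*)=\lambda^*f(u^*)>0$ and $\Delta u^*\ge0$, so it is admissible. This proves (I).

For any $n\ge4$, cover $\overline U$ by finitely many balls of radius $\rho_0$. Estimate (1.3) and the boundary condition show that $u_\lambda$ is bounded in $W^{2,3}(\Omega)$. Therefore $u_\lambda\to u^*$ weakly in $W^{2,3}(\Omega)$ and strongly in $W_0^{1,3}(\Omega)$. The identity
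$$
2S_2(D^2v)=\partial_i\big(\Delta v\,v_i-v_{ij}v_j\big),
$$
valid for $v\in W^{2,3}$, shows that $S_2(D^2u_\lambda)\to S_2(D^2u^*)$ in the sense of distributions. On the other hand, $\lambda f(u_\lambda)$ increases to $\lambda^*f(u^*)$. By monotone convergence, $S_2(D^2u^*)=\lambda^*f(u^*)$ almost everywhere. This proves (II). ∎
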